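\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\para}[1]{\bigskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\smallskip\noindent{\it Proof.}\ }
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Four}{\mathfrak F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
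\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\supp}{supp}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Character Sheaves on Reductive Lie Algebras\\ in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group in characteristic $p>0$. We prove that the Fourier transforms of orbital sheaves on $\fg^*$ (or $\fg$) are the constituents of sheaves induced from cuspidal sheaves. There is no condition on $p$ or on $G$, and the coefficients may be $\ell$-adic or modular. The proof uses no classification, and it includes a uniform proof that $\fg$ and $\fg^*$ have finitely many nilpotent orbits. For $\ell$-adic coefficients we also describe the whole category of equivariant perverse sheaves in terms of cuspidal data and relative Weyl groups.
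\end{abstract}

\section*{Introduction}

The identification of Fourier transforms of orbital sheaves with constituents of sheaves induced from cuspidal ones is due to Lusztig, for large $p$ (\cite{Lu2}). Mirkovi\'c gave an elementary proof, written for $D$-modules and meant to apply also for $p>0$ (\cite{Mi}). It uses an invariant non-degenerate form on $\fg$, the finiteness of the number of nilpotent orbits, and the fact that centralizers of semisimple elements are Levi subalgebras. Accordingly, the treatments in positive characteristic (\cite{Le,Zh}, and \cite{Sa} for modular coefficients) exclude the bad primes. For instance, in $E_8$ with $p=5$ there is a one-parameter family of semisimple classes with centralizer of type $A_4A_4$, and the usual argument does not prevent cuspidal sheaves from living on it.

Our main result is that the theorem holds for every $G$ and every $p$, on $\fg$ and on $\fg^*$, with coefficients in $\Ql$ or $\Fl$, $\ell\neq p$ (4.2). For semisimple $G$ there are finitely many cuspidal sheaves and they have nilpotent support (3.1). There are none if $p$ divides the determinant of the Cartan matrix (3.2). For $\Ql$-coefficients we prove more. Cuspidal sheaves are clean (5.2), and there is an equivalence
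\[
\Perv_G(\fg)\ \cong\ \bigoplus_{(L,\cC)}\Perv_{N_G(L)/L}(\fz_L),
\]
and a similar one for $\fg^*$ (7.1). Here $(L,\cC)$ runs over the finitely many conjugacy classes of cuspidal data and $\fz_L$ is the Lie algebra of the connected center of $L$. This gives a parametrization of character sheaves and a generalized Springer correspondence in all characteristics (7.4). For $D$-modules over $\mathbb C$ the equivalence is a theorem of Gunningham (\cite{Gu}). The ordinary Springer correspondence in bad characteristic is studied in \cite{X1,X3}. For modular coefficients we divide the character sheaves into series, but we do not parametrize the members of a series.

The finiteness of the number of nilpotent orbits comes out as a consequence (3.4). In bad characteristic it is known from a case by case classification, which was completed with a computer by Holt and Spaltenstein for $\fg$ (\cite{HS}), and by Xue for $\fg^*$ (\cite{X2}). I know of no earlier uniform proof.

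Section 1 collects the properties of induction and restriction. The key step is in section 2, where a compactification of the graph of the action shows that all cuspidal sheaves are detected by a single sheaf of finite length. Sections 3 and 4 deduce the main result. The last three sections treat $\Ql$-coefficients.

\subsection*{Notation.}

The field $k$ is algebraically closed of characteristic $p>0$, and $\Lambda$ is $\Ql$ or $\Fl$ with $\ell\ne p$. Tate twists are ignored. We write $D_G(X)$ for the bounded constructible equivariant derived category (\cite{BL}), $\Perv_G(X)$ for its perverse heart, $\D$ for Verdier duality on $X$, and $\Hom^*=\bigoplus_n\Hom^n$ with $\Hom^n(\cA,\cB)=\Hom(\cA,\cB[n])$. A {\em sheaf} is a perverse sheaf. The {\em constituents} of a complex are the irreducible subquotients of its perverse cohomology. The skyscraper at $s$ is $\delta_s$. The Fourier--Deligne transform is $\Four$ (\cite{La}), and for a linear form $\xi$ on a vector space we put $\cL_\xi=\Four\delta_\xi$.

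$G$ is a connected reductive group over $k$ with Lie algebra $\fg$, derived group $G'$ and a maximal torus $T$. The largest central torus is $Z_G$, and $c(G)$ is the determinant of the Cartan matrix. Subgroups, such as the stabilizers $G_x$, are reduced unless we say otherwise. $P=LU$ is a Levi decomposition of a parabolic subgroup, $P^-$ is the opposite parabolic, and $W_L=N_G(L)/L$. Conjugation is written as a left superscript.

\section{Induction and restriction}

This material is essentially known. We include the arguments to make clear that they need no hypothesis on $p$ and no finiteness of orbits.

\para{1.1} A {\em root module} is a finite dimensional representation $V$ of $G$ whose non-zero weights are the roots, each with multiplicity one. Examples are $\fg$ and $\fg^*$. For a connected subgroup $H\supseteq T$ which is an intersection of parabolic and Levi subgroups, let $V_H$ be the sum of $V^T$ and the weight spaces for the roots of $H$, and let $[H]$ be the stack $V_H/H$. If $T\subseteq L$, then $V_P=V_L\oplus V_U$, where $V_U$ is the sum of the weight spaces for the roots of $U$. The space $V_L$ is a root module for $L$. It is $\mathfrak l$ for $V=\fg$ and $\mathfrak l^*$ for $V=\fg^*$.

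The maps $V\xleftarrow{i}V_P\xrightarrow{\pi}V_L$ define two functors $D_G(V)\to D_L(V_L)$,
\[
\Res_P=\pi_*i^!,\qquad \Res'_P=\pi_!i^*,
\]
which are exchanged by duality. They also give maps of stacks $[G]\xleftarrow{\mu}[P]\xrightarrow{\nu}[L]$, with $\mu$ proper and $\nu$ smooth of relative dimension $0$. In these terms
\[
\Res'_P=\nu_!\mu^*[-2\dim U],\qquad\text{and we put}\qquad \Ind_P=\mu_!\nu^*[2\dim U].
\]
Then $\Res'_P$ is left adjoint and $\Res_P$ is right adjoint to $\Ind_P$. All three functors are transitive, by base change. The annihilators of $V_U$ and $V_P$ are $(V^*)_P$ and $(V^*)_U$. So the compatibility of $\Four$ with linear maps shows, as in \cite[4.2]{Mi}, that both restrictions commute with $\Four:D_G(V)\to D_G(V^*)$. By adjunction so does induction.

\para{1.2} {\bf Lemma} (Mackey filtration; compare \cite{AHJR,Gu}). Let $Q$ be a parabolic subgroup with Levi factor $M$. Choose representatives $g$ for $Q\backslash G/P$ such that $M\cap{}^gL$ contains a maximal torus. Then $\Res'_Q\Ind_P\cB$ is an iterated extension of the complexes
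\[
\Ind_{M\cap{}^gP}\,\Res'_{Q\cap{}^gL}({}^g\cB).
\]

\pf The stack $[Q]\times_{[G]}[P]$ is stratified by the stacks $[Q\cap{}^gP]$. The map
\[
f:[Q\cap{}^gP]\longrightarrow[M\cap{}^gP]\times_{[M\cap{}^gL]}[Q\cap{}^gL]
\]
is given by a surjection of groups and a surjection of vector spaces. The kernel of the first is the intersection of the unipotent radicals of $Q$ and ${}^gP$. The kernel of the second is the sum of the corresponding weight spaces, so it has the same dimension. Hence $f$ is smooth of relative dimension $0$ and $f_!f^*\cong\id$. Now apply base change.

\para{1.3} {\bf Lemma} (compare \cite[1.2]{Lu1}). For locally closed $Y\subseteq V$ and $Y'\subseteq V_L$, stable under $G$ and $L$ respectively,
\[
2\dim\big(Y\cap(Y'+V_U)\big)\le\dim Y+\dim Y'.
\]
If $Y'$ is closed and irreducible, then $G\times^P(Y'+V_U)\to V$ is generically finite onto its image, which has dimension $\dim Y'+2\dim U$.

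\pf Put $\cY=Y/G$, $\cY'=Y'/L$ and $\cZ=\mu^{-1}\cY\cap\nu^{-1}\cY'$. Since $2\dim P=\dim G+\dim L$, the inequality says that $2\dim\cZ\le\dim\cY+\dim\cY'$. This is clear for $P=G$. For $P\ne G$ we use induction on $\dim G$.

Consider the stratum of $\nu^{-1}\cY'\times_{[G]}\nu^{-1}\cY'$ indexed by $g$, as in (1.2) with $Q=P$. It has the dimension of $\cZ_1\times_{[L\cap{}^gL]}\cZ_2$, where $\cZ_1\subseteq[L\cap{}^gP]$ and $\cZ_2\subseteq[P\cap{}^gL]$ are the preimages of $\cY'$ and ${}^g\cY'$. Cut $[L\cap{}^gL]$ into strata $\cY''$ over which the fibers of $\cZ_j$ have constant dimension $d_j$. The inequality for $L$ and ${}^gL$ gives $2d_j\le\dim\cY'-\dim\cY''$, so $d_1+d_2+\dim\cY''\le\dim\cY'$. Therefore
\[
2\dim\cZ-\dim\cY\le\dim(\cZ\times_{\cY}\cZ)\le\dim\cY'.
\]
For the last claim let $Y$ be the image.

\para{1.4} {\bf Proposition} (see \cite{BY} for groups). The functors $\Res_P$, $\Res'_P$ and $\Ind_P$ are t-exact.

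\pf Let $\cA\in{}^pD_G^{\le0}(V)$. Choose $G$-stable strata $Y$ such that the stalks of $\cA$ on $Y$ lie in degrees $\le-\dim Y$. Choose $L$-stable strata $Y'$ of $V_L$ on which all functions $y\mapsto\dim(Y\cap(y+V_U))$ are constant. By (1.3) the value on $Y'$ is at most $\frac12(\dim Y-\dim Y')$. So the stalks of $\Res'_P\cA$ on $Y'$ lie in degrees $\le-\dim Y'$. Thus $\Res'_P$ is right t-exact, and dually $\Res_P$ is left t-exact. Braden's theorem (\cite{Br,Ri}), applied to a cocharacter defining $P$ and $L$, says that $\Res_P\cA\cong\Res'_{P^-}\cA$. So both restrictions are t-exact, and then $\Ind_P$ is t-exact by adjunction.

\para{1.5} Let $\chi:V\to\operatorname{Spec}k[V]^G$ be the quotient map and let $\cN=\chi^{-1}\chi(0)$. For $\fg$ and $\fg^*$ this is the usual nilpotent cone. Taking limits along a cocharacter gives $\chi(x+u)=\chi(x)$ for $x\in V_L$, $u\in V_U$. So induction and restriction preserve the property of being supported in a given fiber of $\chi$.

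Each fiber of $\chi$ meets $V^T$ in exactly one orbit of the Weyl group. Indeed, for a Borel subgroup $B\supseteq T$ we have $V=G\cdot V_B$ by (1.3), so the fiber meets $V^T$. For $s\in V^T$ the set $Bs$ is an orbit of a unipotent group, so it is closed, and then so is $Gs$. A fiber contains only one closed orbit, and $Gs\cap V^T=N_G(T)s$ by the conjugacy of maximal tori in $G_s$. In particular $\cN\cap V^T=0$, and it follows that $\cN\cap V_L$ is the nilpotent cone $\cN_L$ of $V_L$.

\para{1.6} Call a complex $\cA\in D_G(V)$ {\em precuspidal} if $\Res_P\cA=0$ for all $P\ne G$. By Braden's theorem one may equally use $\Res'_P$. The property is preserved by $\D$ and $\Four$, and by (1.4) it passes to constituents.

\medskip\noindent
{\bf Lemma.} a) An irreducible $\cK\in\Perv_G(V)$ is a quotient of $\Ind_P\cA$ for some $P=LU$ and some irreducible precuspidal subsheaf $\cA\subseteq\Res_P\cK$. Dually, $\cK$ embeds in a sheaf induced from an irreducible precuspidal sheaf.

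b) The pair $(L,\cA)$ is determined by $\cK$ up to conjugacy.

c) If a precuspidal complex $\cB$ has a non-zero costalk at $x$, then some irreducible precuspidal sheaf is supported in the fiber of $\chi$ through $x$.

\pf a) Take $P$ minimal with $\Res_P\cK\ne0$. This sheaf is precuspidal by transitivity. Take an irreducible subsheaf and use adjunction.

b) We argue as in \cite{AHJR}. Let $(Q,M,\cA')$ be another choice. Then $\cA'$ is a constituent of $\Res_Q\Ind_P\cA\cong\Res'_{Q^-}\Ind_P\cA$. In (1.2) only the $g$ with ${}^gL\subseteq M$ contribute. By symmetry $\dim L=\dim M$, so $M={}^gL$ and $\cA'\cong{}^g\cA$ for one of these $g$.

c) Let $e$ be the inclusion of the fiber. Then $e_*e^!\cB$ is non-zero, and it is precuspidal by (1.5) and base change. Take one of its constituents.

\section{The graph of the action}

In this section $G$ is semisimple of dimension $d$, $V$ is a root module, and $X\subseteq V$ is a $G$-stable affine subspace of the same dimension $d$. Complexes on $X$ are regarded as complexes on $V$. We compare the two direct images of the constant sheaf under the diagonal of $X/G$. The idea of analyzing this diagonal through a compactification of $G$ comes from work on the pseudo-identity functor (\cite{GY,YD}).

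\para{2.1} Let $\iota$ be the map from $G$ to the Grassmannian of $V\oplus V$ which sends $g$ to its graph $\{(v,gv)\}$. It is equivariant for $G\times G$, which acts on $G$ by $(g_1,g_2)g=g_2gg_1^{-1}$. Let $\overline G$ be the closure of $\iota(G)$. The orbit $\iota(G)$ is open in $\overline G$, and $G\to\iota(G)$ is finite.

\medskip\noindent
{\bf Lemma.} Each point of $\partial=\overline G-\iota(G)$ is a $G\times G$-translate of a subspace $z_P=V_P\times_{V_L}V_{P^-}$ with $P\ne G$.

\pf The point is the limit at $t=0$ of $\iota(\gamma)$ for some $\gamma\in G(k((t)))$. By the Cartan decomposition $\gamma=\gamma_2\lambda(t)\gamma_1^{-1}$, with $\gamma_j\in G(k[[t]])$ and $\lambda$ a cocharacter. So the point is a translate of $\lim_{t\to0}\iota(\lambda(t))$. If $v$ has $\lambda$-weight $m$, the line through $(v,t^mv)$ tends to the line through $(v,0)$, $(v,v)$ or $(0,v)$ according as $m>0$, $m=0$ or $m<0$. Thus the limit is $z_P$ for the parabolic defined by $\lambda$. It is proper because $\lambda$ is non-trivial and $G$ is semisimple.

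\para{2.2} Put $E=\{(z,x,y)\in\overline G\times X\times X:\ (x,y)\in z\}$, with the projections
\[
\overline G\xleftarrow{\ \rho\ }E\xrightarrow{\ b\ }X\times X .
\]
The map $b$ is proper. The fibers of $\rho$ are non-empty affine spaces of dimension $d$. This is clear over $\iota(G)$. At $z_P$ it follows by writing $X$ as the translate of a submodule by a $T$-fixed point and decomposing the submodule into weight spaces. So $E$ is defined by a solvable system of affine linear equations of constant rank, and $\rho$ is smooth.

The pull-back of $E$ to $G$ is $G\times X$, on which $b$ becomes $a(g,x)=(x,gx)$. By base change, using the smoothness of $\rho$ for the second equality,
\[
a_!\Lambda=b_*\rho^*\iota_!\Lambda,\qquad a_*\Lambda=b_*\rho^*\iota_*\Lambda .
\]

\para{2.3} {\bf Lemma.} Let $\iota_!\Lambda[d]\to\cQ$ be a morphism in $D_{G\times G}(\overline G)$ which is an isomorphism over $\iota(G)$. If $\cA,\cB\in D_G(X)$ and $\cB$ is precuspidal, then
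\[
\Hom^*_{G\times G}(b_*\rho^*\cQ[d],\ \D\cA\boxtimes\cB)\cong\Hom^*_G(\cA,\cB).
\]

\pf First let $\cQ=\iota_!\Lambda[d]$. The left side is then
\[
\Hom^*_{G\times G}(\Lambda[2d],a^!(\D\cA\boxtimes\cB)).
\]
The $*$-restriction to $1\times X$ is an equivalence $D_{G\times G}(G\times X)\cong D_G(X)$, and it equals the $!$-restriction shifted by $[2d]$. It sends $a^!(\D\cA\boxtimes\cB)$ to $R\mathcal Hom(\cA,\cB)[2d]$. This proves the formula in this case.

In general the left side is $\Hom^*(\cQ[d],\cS)$ for $\cS=\rho_*b^!(\D\cA\boxtimes\cB)$. The cone of $\iota_!\Lambda[d]\to\cQ$ is supported on $\partial$. So it suffices to show that the $!$-restriction of $\cS$ to $\partial$ vanishes, and by (2.1) it suffices to check the costalks at the points $z_P$. By base change such a costalk is the cohomology of the $!$-restriction of $\D\cA\boxtimes\cB$ to the subspace $z_P$. This subspace is the preimage of the diagonal $\Delta$ under $V_P\times V_{P^-}\to V_L\times V_L$. By base change and the K\"unneth formula the costalk is
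\[
R\Gamma\big(V_L,\ \Delta^!(\Res_P\D\cA\boxtimes\Res_{P^-}\cB)\big)=0 .
\]

\para{2.4} {\bf Theorem.} Up to isomorphism, only finitely many irreducible precuspidal sheaves are supported in $X$.

\pf Let $\cA$ be one. By (2.3) with $\cQ=\iota_*\Lambda[d]$, the identity of $\cA$ gives a non-zero morphism $a_*\Lambda[2d]\to\D\cA\boxtimes\cA$. The variety $G\times X$ is smooth of dimension $2d$ and $a$ is affine. So $a_*\Lambda[2d]\in{}^pD^{\le0}$ by Artin's theorem (\cite[4.1.1]{BBD}). Hence the irreducible sheaf $\D\cA\boxtimes\cA$ is a quotient of ${}^pH^0(a_*\Lambda[2d])$. This last sheaf has finite length and does not depend on $\cA$.

\section{Cuspidal sheaves}

From now on $V$ is $\fg$ or $\fg^*$. Dilations and central translations permute the finite sets of (2.4), and this determines where precuspidal sheaves can live.

\para{3.1} {\bf Proposition.} If $G$ is semisimple, there are finitely many irreducible precuspidal sheaves on $V$, and all are supported in $\cN$.

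\pf Finiteness is (2.4) for $X=V$. Suppose one of them is not supported in $\cN$. By (1.6.c) there is one supported in a set $f=c$, where $c\ne0$ and $f$ is a homogeneous invariant of degree $m>0$. Its dilates are irreducible, precuspidal, and supported in the sets $f=t^mc$ for $t\in k^\times$. This contradicts finiteness.

\para{3.2} {\bf Proposition.} If $G$ is reductive and $p$ divides $c(G)$, then every precuspidal complex on $V$ is zero.

\pf Using $\Four$ we may take $V=\fg$. Choose an extension $\widetilde G$ of $G$ by a central torus such that the derived group $H$ of $\widetilde G$ is simply connected (a $z$-extension). Then $\widetilde\fg$ is a root module for $H$. A non-zero precuspidal complex on $\fg$ pulls back along the surjection $\widetilde\fg\to\fg$ to a non-zero precuspidal complex for $H$. By (1.6.c) we get an irreducible precuspidal $\cA\in\Perv_H(\widetilde\fg)$ on whose support all $H$-invariant functions are constant. As $H$ acts trivially on $\widetilde\fg/\fh$, the support lies in a coset $X$ of $\fh=\Lie H$, and (2.4) applies to $X$.

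The scheme-theoretic center of $H$ is diagonalizable of order $c(G)$, so it contains $\mu_p$. Its Lie algebra therefore contains a vector $v\neq 0$, which lies in $\fh$ and is fixed by $H$. The translates of $\cA$ by the vectors $tv$, $t\in k$, are irreducible, precuspidal and supported in $X$. By (2.4), infinitely many of these translations preserve $\supp\cA$.

By Haboush's theorem there is a homogeneous $H$-invariant polynomial $f$ on $\widetilde\fg$ of positive degree with $f(v)\ne0$. For $x\in\supp\cA$, the polynomial $t\mapsto f(x+tv)$ takes the value $f(x)$ infinitely often. But it has positive degree, with leading coefficient $f(v)$. This is a contradiction.

\para{3.3} Let $L$ be a Levi subgroup with $p\nmid c(L)$. The scheme-theoretic center of $L'$ has order dividing $c(L)$, so the isogenies $Z_L\times L'\to L$ and $L'\to L/Z_L$ are \'etale. This gives a decomposition
\[
V_L=\fz_L\oplus V'_L ,
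\]
stable under $N_G(L)$. Here $\fz_L$ is $\Lie Z_L$ or its dual, and $V'_L$ is $\Lie(L/Z_L)$ or its dual. We have $\cN_L\subseteq V'_L$. The Cartan matrix of $L$ is invertible over $k$, so $V'_L$ has no non-zero invariant vectors and $\fz_L=V^L$.

By (1.6.c) and (3.1) for $L/Z_L$, every precuspidal complex on $V_L$ is supported in $\fz_L\times\cN_L$.

A {\em cuspidal datum} is a pair $(L,\cC)$, where $L$ is a Levi subgroup with $p\nmid c(L)$ and $\cC$ is an irreducible precuspidal sheaf on $V'_L$. By (3.1) there are finitely many of these up to conjugacy. The map $\cC\mapsto\Four\cC$ is a bijection between the cuspidal data for $V$ and for $V^*$.

\para{3.4} {\bf Theorem.} a) An irreducible $\cK\in\Perv_G(V)$ supported in a fiber $\Phi$ of $\chi$ is a quotient of some $\Ind_P(\delta_s\boxtimes\cC)$, where $(L,\cC)$ is a cuspidal datum and $s\in\fz_L\cap\Phi$.

b) Every fiber of $\chi$ consists of finitely many orbits. In particular $G$ has finitely many nilpotent orbits in $\fg$ and in $\fg^*$.

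\pf Take $P$ and $\cA$ as in (1.6.a). Then $p\nmid c(L)$ by (3.2). For $s\in\fz_L$ and $n\in\cN_L$ we have $\chi(s+n)=\chi(s)$, since $s$ lies in the closure of $L(s+n)$. So $\cA$ is supported in $(\fz_L\cap\Phi)\times\cN_L$. The set $\fz_L\cap\Phi$ is finite by (1.5). As $\cA$ is irreducible, it is of the form $\delta_s\boxtimes\cC$. This proves a).

Up to conjugacy there are finitely many choices of $(P,L,\cC,s)$, and each induced sheaf has finite length. So only finitely many irreducible equivariant sheaves are supported in $\Phi$. Distinct orbits $\cO\subseteq\Phi$ give distinct sheaves $\IC(\cO,\Lambda)$, and b) follows.

\para{3.5} {\bf Corollary.} The irreducible precuspidal sheaves on $V_L$ are the products $\cM\boxtimes\cC$, where $(L,\cC)$ is a cuspidal datum and $\cM$ is an irreducible sheaf on $\fz_L$.

\pf Such products are irreducible and precuspidal. Conversely, by (3.2)--(3.4) an irreducible precuspidal sheaf is the intermediate extension of an irreducible equivariant local system on $S\times Lx$, with $S\subseteq\fz_L$ smooth and connected and $x\in\cN_L$. This local system is an irreducible representation of $\pi_1(S)\times\pi_0(L_x)$, so it is an external product. The same then holds for the sheaf, and the second factor is precuspidal by the K\"unneth formula.

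\section{Admissible sheaves}

\para{4.1} An irreducible sheaf in $\Perv_G(V)$ is {\em orbital} if its support has a dense orbit. By (3.4) this happens exactly when it is supported in one fiber of $\chi$. A {\em character sheaf} on $V$ is the Fourier transform of an orbital sheaf on $V^*$.

An irreducible precuspidal sheaf $\cA$ on $V_L$ is {\em cuspidal} if it has a central character, meaning that $\Four\cA$ is supported in one fiber of $(V_L)^*\to(V^L)^*$. By (3.5) the cuspidal sheaves are the products $\cL_\xi\boxtimes\cC$, for cuspidal data $(L,\cC)$ and $\xi\in\fz_L^*$. So the definition agrees with \cite[4.6]{Mi}. The constituents of the sheaves $\Ind_P\cA$ with $\cA$ cuspidal are called {\em admissible}.

\para{4.2} {\bf Theorem.} Let $G$ and $p$ be arbitrary, let $V$ be $\fg$ or $\fg^*$, and let $\Lambda$ be $\Ql$ or $\Fl$. Let $\cK\in\Perv_G(V)$ be irreducible.

(i) $\cK$ is a character sheaf if and only if it is admissible.

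(ii) In that case $\cK$ is a quotient of some $\Ind_P\cA$ with $\cA$ cuspidal, and the pair $(L,\cA)$ is unique up to conjugacy.

(iii) If $G$ is semisimple, the following are equivalent: (a) $\cK$ is cuspidal; (b) $\cK$ and $\Four\cK$ have nilpotent support; (c) $\cK$ is an orbital character sheaf.

\pf The constituents of a sheaf $\Ind_P(\delta_\xi\boxtimes\cC)$ on $V^*$ are supported in one fiber of $\chi$, so they are orbital. By (3.4.a) every orbital sheaf is a quotient of such an induced sheaf. Now
\[
\Four\Ind_P(\delta_\xi\boxtimes\cC)=\Ind_P(\cL_\xi\boxtimes\Four\cC),
\]
and the sheaves $\cL_\xi\boxtimes\Four\cC$ are exactly the cuspidal sheaves. This gives (i) and the existence in (ii). Uniqueness is (1.6.b).

In (iii), (a) implies (b) by (3.1), and (b) implies (c) by (3.4). Assume (c). The proof of (3.4.a) gives a subsheaf $\delta_s\boxtimes\cC$ of some $\Res_P\cK$. Then $\cL_s\boxtimes\Four\cC$ is a subsheaf of $\Res_P\Four\cK$, so it is supported in one fiber of $\chi$. By (1.5) the set $\fz_L^*$ is finite. Hence $Z_L=1$, $L=G$ and $\cK=\cC$.

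\para{4.3} {\bf Remark.} In \cite{Mi} character sheaves are defined through the horocycle transform. After Fourier transform, that definition gives the constituents of the complexes $\mu_!\cB$, where $\mu:[B]\to[G]$ for a Borel subgroup $B$, and $\cB$ is supported over a finite subset of $V^T$. These are exactly the orbital sheaves, so the two definitions agree for all $p$. Indeed, they are orbital by (3.4). Conversely, for $\cK=\IC(\cO,\cE)$ take $\cB=\mu^*\cK$, which is allowed by (1.5). Then $\mu_!\cB$ is supported in $\overline\cO$. Since $\mu$ is proper and surjective, its lowest ordinary cohomology sheaf on $\cO$ contains $\cE$. So $\cK$ is a constituent.

\section{Cleanness}

In the rest of the paper $\Lambda=\Ql$. We use the decomposition theorem for sheaves of geometric origin (\cite[6.2]{BBD}, and \cite{BL} for the equivariant form). Orbital sheaves are of geometric origin, since an equivariant local system on an orbit has finite monodromy.

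\para{5.1} {\bf Lemma.} Let $\cK$ be irreducible, of geometric origin and not precuspidal. Then $\Hom_G^*(\cK,\cB)=\Hom_G^*(\cB,\cK)=0$ for all precuspidal $\cB$.

\pf In (1.6.a) we have $P\ne G$ and $\cA$ is of geometric origin. So $\Ind_P\cA$ is semisimple and $\cK$ is a summand. Now use the two adjunctions.

\para{5.2} {\bf Theorem.} Let $G$ be semisimple, with cuspidal sheaves $\cC_1,\dots,\cC_r$. Then $\Hom_G^*(\cC_i,\cC_j)$ is $\Lambda$ for $i=j$ and zero for $i\ne j$. Each $\cC_i$ is clean, that is, it is the extension by zero from the dense orbit of its support.

\pf In (2.3) take $X=V$, and let $\cQ$ be the intermediate extension from $\iota(G)$ of the direct image of $\Lambda[d]$. By the decomposition theorem $\cS=b_*\rho^*\cQ[d]$ is a sum of shifts of irreducible sheaves of geometric origin. An irreducible precuspidal sheaf for $G\times G$ comes from a local system on a product of nilpotent orbits. So it is an external product, and hence one of the $\D\cC_u\boxtimes\cC_v$. Define two $r\times r$ matrices by
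\begin{align*}
h_{ij}&=\textstyle\sum_n\dim\Hom_G^n(\cC_i,\cC_j)\,t^n,\\
m_{uv}&=\textstyle\sum_n\big(\text{multiplicity of }(\D\cC_u\boxtimes\cC_v)[n]\text{ in }\cS\big)\,t^n .
\end{align*}
The Poincar\'e series of $\Hom^*_{G\times G}(\cS,\D\cC_i\boxtimes\cC_j)$ is $h_{ij}$ by (2.3). By (5.1) and the K\"unneth formula it is also $\sum_{u,v}h_{iu}m_{uv}h_{vj}$. So $h=hmh$. Since $h\equiv1\pmod t$, we get $m=h^{-1}$. If $h\ne1$, the lowest terms of $h-1$ and $m-1$ are negatives of each other. This is impossible, as $h$ and $m$ have non-negative coefficients. So $h=1$.

Let $\cO$ be the dense orbit in $\supp\cC_i$. An equivariant complex on $\overline\cO-\cO$ has orbital constituents different from $\cC_i$. By the above and (5.1) it receives no non-zero morphism from $\cC_i$. So the restriction of $\cC_i$ to $\overline\cO-\cO$ is zero.

\para{5.3} Let $R_L=H^*_{L/L'}(\mathrm{pt})=H^*_{Z_L}(\mathrm{pt})$. This is a polynomial ring generated in degree $2$, on which $W_L$ acts faithfully. Pull-back along the isogeny $L\to L/L'\times L/Z_L$ is fully faithful on equivariant derived categories. So for cuspidal data $(L,\cC)$, $(L,\cC')$ and sheaves $\cM,\cM'$ on a variety with trivial action, (5.2) and the K\"unneth formula give
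\[
\Hom_L^*(\cM\boxtimes\cC,\cM'\boxtimes\cC')=
\begin{cases}R_L\otimes\Hom^*(\cM,\cM')&\text{if }\cC=\cC',\\
0&\text{if }\cC\not\cong\cC'.\end{cases}
\]
This formula and (5.1) hold, with the same proofs, when the acting group is replaced by its quotient by a central torus.

\section{Relative Weyl groups}

Fix a cuspidal datum $(L,\cC)$ and a parabolic $P=LU$. Put $R=R_L$, $\cA=\delta_0\boxtimes\cC$ and $\cI=\Ind_P\cA$. The sheaf $\cI$ is semisimple.

\para{6.1} {\bf Theorem.} The group $W_L$ fixes $\cC$ and permutes simply transitively the parabolics with Levi factor $L$. There is an isomorphism $\Lambda[W_L]\cong\End(\cI)$.

\medskip
The usual construction uses regular elements of $\fz_L$, which need not exist for small $p$. We use localization in equivariant cohomology instead, in the spirit of \cite{Lu3}. The proof occupies (6.2)--(6.6).

\para{6.2} Let $\cK\in\Perv_G(V)$ be supported in $\cN$, and let $j:V_L\hookrightarrow V$. Consider the following graded modules over $\Hom_L^*(\cA,\cA)=R$:
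\[
H(\cK)=\Hom^*_L(\cA,j^!\cK),\qquad
H_P(\cK)=\Hom_L^*(\cA,\Res_P\cK)=\Hom_G^*(\cI,\cK).
\]
A constituent $\cB$ of $\Res_P\cK$ is supported in $\cN_L$. By (5.1) and (5.3), $\Hom^*_L(\cA,\cB)$ is $R$ if $\cB\cong\cA$ and zero otherwise. Since $R$ lives in even degrees, the long exact sequences break up. So $H_P(\cK)$ is the free $R$-module on its degree zero part $H^0_P(\cK)$.

The closed embedding $V_L\subseteq V_P$ gives a morphism $j^!\cK\to\Res_P\cK$, and hence a map $c_P:H(\cK)\to H_P(\cK)$. The cone of this morphism is a direct image from $V_L\times(V_U-0)$, where the $L$-equivariant Euler class of $V_U$ vanishes. So this class kills the kernel and cokernel of $c_P$. It acts through its image in $\Hom^*_L(\cA,\cA)=R$. That image is non-zero, because on a $Z_L$-equivariant stalk of $\cA$ it acts by the product of the roots of $U$ restricted to $Z_L$.

Thus $c_P$ becomes an isomorphism once all non-zero homogeneous elements of $R$ are inverted. We use it to embed $H_P(\cK)$ in the localized module $H(\cK)_{\rm loc}$.

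Let $Q=MU_Q$ be a parabolic with $P\subseteq Q$ and $L\subseteq M$. The inclusions $V_L\subseteq V_L+V_{U_Q}\subseteq V_P$ factor $c_P$ as
\[
H(\cK)\longrightarrow H(\Res_Q\cK)\xrightarrow{\ c_{P\cap M}\ }H_{P\cap M}(\Res_Q\cK)=H_P(\cK).\tag{$*$}
\]
The first arrow depends on $Q$ but not on $P$.

\para{6.3} {\bf Lemma.} The submodule $H_P(\cK)\subseteq H(\cK)_{\rm loc}$ is the same for all parabolics $P$ with Levi factor $L$.

\pf These parabolics correspond to the chambers cut out by the roots in $X_*(Z_L)\otimes\mathbb R$. It suffices to compare two adjacent ones. They lie in a parabolic $Q=MU_Q$ such that $L$ is a maximal proper Levi subgroup of $M$. By $(*)$ we may replace $(G,\cK)$ by $(M,\Res_Q\cK)$, so we assume that $L$ is maximal in $G$.

The sheaves $\cK$ and $\cA$ are equivariant for $G/Z_G$ and $L/Z_G$. Repeat (6.2) for these groups, and mark the resulting objects with a bar. Now $\overline R=\Lambda[u]$ has one generator, and its localization is $\Lambda[u,u^{-1}]$. So $\overline H{}^0_P(\cK)$ is the whole degree zero part of $\overline H(\cK)_{\rm loc}$, and it does not depend on $P$. Its image under $\overline H(\cK)_{\rm loc}\to H(\cK)_{\rm loc}$ is $H^0_P(\cK)$, since morphisms of sheaves are the same for $L$ and $L/Z_G$. This image generates $H_P(\cK)$.

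\para{6.4} {\bf Lemma.} Let $W'\subseteq W_L$ be the stabilizer of $\cC$. Then $\End(\cI)$ has a basis of invertible elements $\theta_w$, $w\in W'$, with $\theta_v\theta_w\in\Lambda^\times\theta_{vw}$. If $Q=MU_Q$ is as in (6.2) and $w\in W'$ is represented in $M$, then up to a scalar $\theta_w$ is obtained by $\Ind_Q$ from the corresponding element for $M$.

\pf For $w\in W'$ choose a representative $n$ and an isomorphism ${}^n\cA\cong\cA$. Conjugation by $n$ and the equivariance of $\cK$ define an automorphism $T_w$ of the graded space $H(\cK)$. It satisfies $T_w(rh)=w(r)T_w(h)$ for $r\in R$, and it commutes with all morphisms $\cK\to\cK'[m]$. Inner automorphisms of $L$ act trivially on $D_L(V_L)$, and $\operatorname{Aut}\cA=\Lambda^\times$. So the choices change $T_w$ only by a scalar, and $T_vT_w\in\Lambda^\times T_{vw}$.

After localization $T_w$ carries $H_P(\cK)$ to $H_{{}^nP}(\cK)$. By (6.3) it therefore acts on $H_P(\cK)=\Hom_G^*(\cI,\cK)$. By naturality $T_w(f)=f\circ T_w(\id_\cI)$. Put $\theta_w=T_{w^{-1}}(\id_\cI)$. These elements are invertible and multiply as stated. The claim about $\Ind_Q$ holds because the first arrow of $(*)$ commutes with conjugation by $N_M(L)$.

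Suppose that $\sum a_wT_w(\id_\cI)=0$ with $a_w\in\Lambda$. Then $\sum a_wT_w$ vanishes on all of $H_P(\cI)$. Applying it to $r\cdot\id_\cI$ gives
\[
\textstyle\sum_w w(r)\,a_wT_w(\id_\cI)=0\qquad\text{for all }r\in R.
\]
The module $H_P(\cI)$ is free, and distinct automorphisms of $R$ are linearly independent over its fraction field. So all $a_w$ vanish. Finally, by (1.2) the constituents of $\Res'_P\cI$ are the sheaves ${}^w\cA$, one for each $w\in W_L$. Hence $\End(\cI)=\Hom(\Res'_P\cI,\cA)$ has dimension at most $|W'|$.

\para{6.5} Write $\cA=\IC(\cO,\cE)$ and put $\Sigma=G\cdot(\overline\cO+V_U)$. By (1.3), $\dim\Sigma=\dim\cO+2\dim U$, and a general fiber of $G\times^P(\overline\cO+V_U)\to\Sigma$ is finite and lies over $\cO$. So $\cI$ has a non-zero stalk at a general point of $\Sigma$.

\medskip\noindent
{\bf Lemma.} Suppose that $L$ is a maximal proper Levi subgroup. Then $W'=W_L=\{1,s\}$ has order two, and $\cI=\cK_+\oplus\cK_-$, where $\cK_\pm$ are irreducible, $\supp\cK_+=\Sigma$ and $\dim\supp\cK_-<\dim\Sigma$. After rescaling, $\theta_s$ acts by $\pm1$ on $\cK_\pm$.

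\pf We have just seen that some irreducible summand $\cK_+$ has support $\Sigma$. To find a second summand, let $x\in\cO$. The group $L_x\cap G_x^\circ$ is the centralizer of the torus $Z_L$ in $G_x^\circ$, so it is connected. Thus $\pi_0(L_x)$ embeds in $\pi_0(G_x)$, and there is an irreducible equivariant local system $\cE'$ on $Gx$ such that $\cE$ is a summand of $\cE'|_\cO$. Put $\cK_-=\IC(Gx,\cE')$.

The $!$-restriction of $\cK_-$ to the smooth subvariety $\cO\subseteq Gx$ is a shift of $\cE'|_\cO$. Since $\cA$ is clean, $H(\cK_-)$ is a shift of $\Hom_L^*(\cE,\cE'|_\cO)$. This has the summand $\Hom_L^*(\cE,\cE)=\Hom_L^*(\cA,\cA)=R$. So $H(\cK_-)_{\rm loc}\ne0$, and (6.2) gives $\Hom(\cI,\cK_-)\ne0$.

Next we show that $\dim Gx<\dim\Sigma$. By the Hilbert--Mumford criterion for $L$, we can choose $T\subseteq L$ and a Borel subgroup $T\subseteq B\subseteq P$ such that $x$ is a sum of weight vectors for positive roots. For $u\in U$ the vector $ux-x$ lies in $V_U$ and involves only roots of height at least two. Some root of $U$ is simple, so $\dim Ux<\dim U$ and $\dim U_x>0$. Since $G_x\supseteq L_xU_x$,
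\[
\dim Gx\le\dim\cO+2\dim U-\dim U_x<\dim\Sigma .
\]

It follows that $|W'|=\dim\End(\cI)\ge2$. On the other hand $|W_L|\le2$, since this finite group acts faithfully on $X_*(Z_L)\otimes\mathbb R$ and fixes a hyperplane pointwise. So $W'=W_L$ has order two and $\cI=\cK_+\oplus\cK_-$. The last claim holds because $\theta_s^2$ is a scalar and $\theta_s$ is not.

\para{6.6} {\it Proof of 6.1.} Each root hyperplane in $X_*(Z_L)\otimes\mathbb R$ determines a Levi subgroup $M$ in which $L$ is maximal. By (6.5) for $M$, the group $W'$ contains a reflection in that hyperplane. So the reflections $s$ in the walls of the chamber of $P$ generate a subgroup of $W'$ which is transitive on chambers. The group $W_L$ acts freely on chambers, because $N_G(L)\cap P=L$. Hence these $s$ generate $W_L$, and $W'=W_L$.

We normalize the $\theta_w$ as in \cite[\S9]{Lu1}. For each $s$ let $Q=MU_Q\supseteq P$ be the parabolic of the wall. Then $\cI=\Ind_Q\cK_+\oplus\Ind_Q\cK_-$, and by (6.4) and (6.5) we can take $\theta_s$ to be $\pm1$ on these summands. The second summand has support of dimension less than $\dim\Sigma$. So each $\theta_s$ acts as $1$ on the non-zero stalk of $\cI$ at a general point of $\Sigma$. Every $\theta_w$ is proportional to a product of such elements, so it can be rescaled to act as $1$ on this stalk. Then $\theta_v\theta_w=\theta_{vw}$.

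\section{The category of equivariant sheaves}

The group $W_L$ need not act faithfully on $\fz_L$. By $\Perv_{W_L}(\fz_L)$ we always mean sheaves with an equivariant structure for the whole group.

\para{7.1} {\bf Theorem.} For all $G$ and $p$, and for $V=\fg$ or $\fg^*$, there is an equivalence of categories
\[
\Theta:\ \bigoplus_{(L,\cC)}\Perv_{W_L}(\fz_L)\ \longrightarrow\ \Perv_G(V),\qquad
\Theta(\cM)=\big(\Ind_P(\cM\boxtimes\cC)\big)^{W_L}.
\]
The sum is over the finitely many conjugacy classes of cuspidal data.

\medskip
We first construct the action which appears in this formula. Keep the notation of section 6, and write $W=W_L$, $\fz=\fz_L$ and $J(\cM)=\Ind_P(\cM\boxtimes\cC)$.

\para{7.2} {\bf Lemma.} There are isomorphisms $\tau_{w,\cM}:J(\cM)\to J(w_*\cM)$ for $w\in W$, natural in $\cM\in\Perv(\fz)$, with $\tau_{vw,\cM}=\tau_{v,w_*\cM}\circ\tau_{w,\cM}$. For $n=0,1$ the map
\[
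\bigoplus_{w\in W}\Hom^n(w_*\cM,\cM')\longrightarrow\Hom_G^n(J\cM,J\cM'),\qquad(f_w)\mapsto\sum_wJ(f_w)\,\tau_{w,\cM},
\]
is bijective.

\pf We spread the $\theta_w$ over a parameter space $Y$, which is a copy of $\fz$ with trivial $G$-action. Section 1 applies to the root module $Y\times V$. By base change and the projection formula, $\Ind_P$, $\Res'_P$ and their adjunction are compatible with restriction to a point of $Y$, with tensoring by a complex on $Y$, and with $!$-direct image along $Y$.

For $g\in GL(\fz)$ let $\cB_g$ be the sheaf on $Y\times V_L$ which is the external product of the constant perverse sheaf on the graph $\{(y,gy)\}\subseteq Y\times\fz$ with $\cC$. Put $\cU=\Ind_P\cB_1$. Then $\Ind_P\cB_g=g^*\cU$, where $g$ acts on $Y$. By (5.3),
\[
\Hom_L^*(\cB_g,\cB_h)=R[-2\operatorname{rank}(g-h)].
\]
This vanishes in odd degrees, so the Mackey filtration splits:
\[
\Res'_P\cU\cong\bigoplus_{w\in W}\cB_{\bar w},
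\]
where $\bar w$ is the image of $w$ in $GL(\fz)$.

Put $F_g=\Hom(\cU,g^*\cU)=\Hom(\Res'_P\cU,\cB_g)$. It has a basis given by the projections to the summands with $\bar w=g$. Restriction to $0\in Y$, shifted by $[-\dim\fz]$, sends every $\cB_g$ to $\cA$ and every $g^*\cU$ to $\cI$. It therefore gives an isomorphism
\[
\bigoplus_gF_g\ \cong\ \Hom\Big(\bigoplus_{w\in W}\cA,\ \cA\Big)=\End(\cI).
\]
This is a grading of the algebra $\End(\cI)$: for $\alpha\in F_g$ and $\beta\in F_h$ the product is $h^*(\alpha)\circ\beta\in F_{gh}$.

We claim that $\theta_w\in F_{\bar w}$. It suffices to treat the generators $s$ of (6.6). By transitivity of induction we may then assume that $L$ is maximal. If $\bar s=1$ there is nothing to prove. Otherwise $F_1$ consists of the scalars, and $F_{\bar s}$ is spanned by an element $\alpha+\beta\theta_s$ with $\alpha,\beta\in\Lambda$ and $\beta\ne0$. Its square lies in $F_1$, so $\alpha=0$.

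Thus the $\theta_w$ are restrictions of unique morphisms $\tau_w:\cU\to\bar w^*\cU$, and these satisfy $\tau_1=\id$ and $\tau_{vw}=\bar w^*(\tau_v)\circ\tau_w$. Those with $\bar w=g$ form a basis of $F_g$. So their adjoints add up to an isomorphism $\Res'_P\cU\to\bigoplus_w\cB_{\bar w}$.

Now tensor with $\cM[-\dim\fz]$, placed on $Y$, and take the $!$-direct image along $Y$. This sends $\cB_g$ to $g_*\cM\boxtimes\cC$ and $g^*\cU$ to $J(g_*\cM)$. We obtain the maps $\tau_{w,\cM}$, and their adjoints add up to an isomorphism
\[
\Res'_PJ(\cM)\cong\bigoplus_ww_*\cM\boxtimes\cC .
\]
The last claim follows from adjunction and (5.3), since $R^0=\Lambda$ and $R^1=0$.

\para{7.3} {\it Proof of 7.1.} Let $\cM$ be $W$-equivariant, with structure maps $\phi_w:w_*\cM\to\cM$. Then $\sigma_w=J(\phi_w)\tau_{w,\cM}$ is an action of $W$ on $J(\cM)$, and $\Theta(\cM)$ is its subsheaf of invariants. The functor $\Theta$ is exact. For any sheaf $\cM$ on $\fz$ we have
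\[
J(\cM)\cong\Theta\Big(\bigoplus_{w\in W}w_*\cM\Big).\tag{$**$}
\]

Let $\cM$ and $\cM'$ be equivariant and let $n=0$ or $1$. By (7.2), every element of $\Hom_G^n(J\cM,J\cM')$ is uniquely a sum $\sum J(f_w)\sigma_w$ with $f_w\in\Hom^n(\cM,\cM')$. Also $\sigma_wJ(f)\sigma_w^{-1}=J(w\cdot f)$. Taking invariants for $W\times W$ gives
\[
\Hom_G^n(\Theta\cM,\Theta\cM')=\Hom^n(\cM,\cM')^W .
\]
The right side is $\operatorname{Ext}^n(\cM,\cM')$ in $\Perv_W(\fz)$.

Next let $(M,\cC')$ be a cuspidal datum not conjugate to $(L,\cC)$, and let $Q$ be a parabolic with Levi factor $M$. Compute
\[
\Hom_G^*\big(\Ind_P(\cM\boxtimes\cC),\ \Ind_Q(\cM'\boxtimes\cC')\big)
\]
by adjunction and (1.2). Both inducing sheaves are precuspidal, so only the terms with ${}^gL=M$ remain. These vanish by (5.3). So $\Theta$ is fully faithful on the whole direct sum and bijective on $\operatorname{Ext}^1$. Being exact, it has an essential image which is closed under images of morphisms and under extensions.

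By (6.1), two triples $(P,L,\cC)$ are conjugate as soon as the pairs $(L,\cC)$ are. So by (3.5) and $(**)$, every sheaf induced from an irreducible precuspidal sheaf is in the essential image. By (1.6.a) every irreducible sheaf is the image of a morphism between two such induced sheaves. Since all sheaves have finite length, $\Theta$ is an equivalence.

\para{7.4} {\bf Corollary.} Let $G$ and $p$ be arbitrary and let $V$ be $\fg$ or $\fg^*$.

a) Character sheaves on $V$ are in bijection with conjugacy classes of quadruples $(L,\cC,\xi,\varrho)$, where $(L,\cC)$ is a cuspidal datum, $\xi\in\fz_L^*$, and $\varrho$ is an irreducible representation of the stabilizer $W_{L,\xi}$. The sheaf attached to a quadruple is a direct summand of $\Ind_P(\cL_\xi\boxtimes\cC)$ of multiplicity $\dim\varrho$.

b) Pairs consisting of a nilpotent orbit in $V$ and an irreducible equivariant local system on it are in bijection with conjugacy classes of triples $(L,\cC,\varrho)$, where $\varrho$ is an irreducible representation of $W_L$.

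\pf The sheaf $\cL_\xi$ is canonically $W_{L,\xi}$-equivariant. By Clifford theory, the $W_L$-equivariant sheaves induced from the sheaves $\varrho\otimes\cL_\xi$ are irreducible and distinct. They are the summands of $\bigoplus_ww_*\cL_\xi$, with multiplicities $\dim\varrho$. So a) follows from (4.2), (7.1) and $(**)$. For b) replace $\cL_\xi$ by $\delta_0$ and use (3.4.a).

\begin{thebibliography}{AHJR}

\bibitem[AHJR]{AHJR} P. Achar, A. Henderson, D. Juteau, S. Riche, {\em Modular generalized Springer correspondence III: exceptional groups}, arXiv:1507.00401.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\em Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BL]{BL} J. Bernstein, V. Lunts, {\em Equivariant sheaves and functors}, Lecture Notes in Math. 1578 (1994).

\bibitem[BY]{BY} R. Bezrukavnikov, A. Yom Din, {\em On parabolic restriction of perverse sheaves}, Publ. RIMS 57 (2021).

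\bibitem[Br]{Br} T. Braden, {\em Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[GY]{GY} D. Gaitsgory, A. Yom Din, {\em An analog of the Deligne--Lusztig duality for $(\fg,K)$-modules}, Adv. Math. 333 (2018).

\bibitem[Gu]{Gu} S. Gunningham, {\em Generalized Springer theory for $D$-modules on a reductive Lie algebra}, Selecta Math. 24 (2018); arXiv:1510.02452.

\bibitem[HS]{HS} D. Holt, N. Spaltenstein, {\em Nilpotent orbits of exceptional Lie algebras over algebraically closed fields of bad characteristic}, J. Austral. Math. Soc. Ser. A 38 (1985).

\bibitem[La]{La} G. Laumon, {\em Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[Le]{Le} E. Letellier, {\em Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859 (2005).

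\bibitem[Lu1]{Lu1} G. Lusztig, {\em Intersection cohomology complexes on a reductive group}, Invent. Math. 75 (1984).

\bibitem[Lu2]{Lu2} G. Lusztig, {\em Fourier transforms on a semisimple Lie algebra over $\mathbb F_q$}, Lecture Notes in Math. 1271 (1987).

\bibitem[Lu3]{Lu3} G. Lusztig, {\em Cuspidal local systems and graded Hecke algebras I}, Publ. Math. IH\'ES 67 (1988).

\bibitem[Mi]{Mi} I. Mirkovi\'c, {\em Character sheaves on reductive Lie algebras}, Moscow Math. J. 4 (2004); arXiv:math/0411532.

\bibitem[Ri]{Ri} T. Richarz, {\em Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem[Sa]{Sa} C. Sandvik, {\em Modular character sheaves on reductive Lie algebras}, arXiv:2407.14678.

\bibitem[X1]{X1} T. Xue, {\em Nilpotent orbits in classical Lie algebras over finite fields of characteristic 2 and the Springer correspondence}, arXiv:0808.2995.

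\bibitem[X2]{X2} T. Xue, {\em Nilpotent coadjoint orbits in small characteristic}, arXiv:1112.2399.

\bibitem[X3]{X3} T. Xue, {\em Springer correspondence for exceptional Lie algebras and their duals in small characteristic}, arXiv:1602.00340.

\bibitem[YD]{YD} A. Yom Din, {\em On the Deligne--Lusztig involution for character sheaves}, Selecta Math. 25 (2019).

\bibitem[Zh]{Zh} T. Zhou, {\em Character sheaves on reductive Lie algebras in positive characteristic}, arXiv:2404.19210.

\end{thebibliography}

\end{document}
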